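\documentclass{article}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\Gr}{\mathsf G}
\newcommand{\eps}{\varepsilon}
\newcommand{\D}{\mathcal D}
\newcommand{\bg}{\mathbf g}
\newcommand{\bh}{\mathbf h}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Aff}{Aff}

\title{The realisation problem for lattice-ordered groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine whether unital Abelian lattice-ordered groups of arbitrary cardinality are groups of Murray--von Neumann dimensions. For von Neumann regular rings the answer is positive: every such group is, functorially, the $K_0$ of a unit-regular algebra over any given field. Metrically complete groups are realised by metrically complete rings, and the denominators of their dual arithmetic spaces become matrix sizes. For AF algebras the answer is negative: the group of McNaughton functions in $\aleph_4$ variables is not the $K_0$ of any $\mathrm C^*$-algebra with real rank zero, stable rank one and trivial $K_1$. Consequently the classical realisation of countable lattice-ordered groups by AF algebras cannot be made functorial. Finally, metric completeness is no substitute for the lattice order: there is a Choquet simplex that is not the trace simplex of any unital $\mathrm C^*$-algebra.
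\end{abstract}

\section{Introduction}

Denote by $\Gr$ the category of Abelian lattice-ordered groups ($\ell$-groups) with a strong unit $1$, and of lattice-group homomorphisms preserving $1$. One reason for the interest in $\Gr$ is that its countable objects are groups of \emph{dimensions}. The dimension of an idempotent matrix over a ring is its class in the ordered group $K_0$, and the countable objects of $\Gr$ classify the separable approximately finite-dimensional (AF) $\mathrm C^*$-algebras whose dimensions form a lattice \cite{EHS,Mun}.

Abbadini, Marra and Spada \cite{AMS} study the objects of $\Gr$ that are \emph{metrically complete}, that is, Archimedean and complete in the norm $\|g\|=\inf\{p/q \mid q|g|\le p\}$. They prove that these are dual to the \emph{normal a-spaces}. Such a space is a compact Hausdorff space $X$ with a suitable denominator function $\zeta\colon X\to\N$. Its dual group $\mathrm C_a(X)$ consists of the continuous real functions that take a value in $\frac1{\zeta(x)}\Z$ at each $x$ with $\zeta(x)>0$. One of their two motivations is that these functions should be read as dimensions of an AF algebra. However, a single point of denominator $0$ forces $\mathrm C_a(X)$ to have at least the cardinality of the continuum, and the known realisation theorem stops at $\aleph_1$.

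To state it we fix some terms. Rings and algebras are unital, and $K_0$ always carries its order and the class of the unit. An algebra over a field is \emph{locally matricial} if it is a directed union of finite products of full matrix algebras. Such algebras are \emph{unit-regular}: each $a$ satisfies $aba=a$ for some invertible $b$. We use \emph{AF} in its widest sense, meaning that each finite subset lies arbitrarily close to a finite-dimensional $*$-subalgebra (cf.\ \cite{FK}).

\begin{theorem}[Effros, Handelman and Shen \cite{EHS}; Goodearl and Handelman \cite{GH}; Wehrung \cite{Weh98}]\label{t:known}
Every unital dimension group of cardinality at most $\aleph_1$ is the $K_0$ of a locally matricial algebra, and likewise of an AF $\mathrm C^*$-algebra. Some unital dimension group of cardinality $\aleph_2$ is not the $K_0$ of any unit-regular ring.
\end{theorem}

Wehrung's counterexample is not lattice-ordered, and for lattices the evidence has been positive. Every bounded distributive lattice is the lattice of finitely generated ideals of a locally matricial algebra \cite{Ruz}. The positive cone of every Abelian $\ell$-group is the type monoid of a Boolean inverse semigroup \cite{Weh17}. So we ask: \emph{is every object of $\Gr$ a group of dimensions?} To our knowledge this has remained open both for AF algebras and for regular rings. The two cases have opposite answers.

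\begin{theorem}\label{t:A}
For every field $k$ there is a functor $R$ from $\Gr$ to unit-regular $k$-algebras with a natural isomorphism $K_0(R(G))\cong G$. On metrically complete groups there is such a functor whose values are metrically complete regular rings in the sense of \cite{GooMC}.
\end{theorem}

For a set $I$, let $\nabla_I$ be the $\ell$-group of functions on $[0,1]^I$ generated by $1$ and the coordinates. Its elements are continuous, depend on finitely many coordinates, and are piecewise affine with integer coefficients. Its unit interval is the free MV-algebra on $I$. Thus any map from $I$ to the unit interval of $G\in\Gr$ extends uniquely to a morphism $\nabla_I\to G$ \cite{Mun}.

\begin{theorem}\label{t:B}
Let $|I|\ge\aleph_4$. Then $\nabla_I$ is not the $K_0$ of any $\mathrm C^*$-algebra of real rank zero and stable rank one with $K_1=0$; in particular, it is not the $K_0$ of any AF algebra. Nor is it the $K_0$ of a locally matricial algebra over a field of characteristic other than $2$.
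\end{theorem}

The reason for the difference can be seen at a rational point of the cube, where any realisation becomes a matrix ring over a division ring. Addition of dimensions is witnessed there by isomorphisms $k^a\oplus k^b\to k^{a+b}$. Exchanging the two summands produces the sign $(-1)^{ab}$, whose exponent is quadratic. In a locally matricial algebra with $K_0=\nabla_I$, on the other hand, determinants have piecewise linear exponents. With countably many variables the conflict can be avoided by making fresh choices at each stage. With enough variables the choices are forced to be coherent, and the conflict becomes a contradiction. A regular ring escapes this by using a noncommutative division ring. Over a free skew field, generic matrices supply all the required isomorphisms at once.

Our last result shows that the lattice order in Theorem \ref{t:A} cannot be traded for metric completeness. For a Choquet simplex $K$, the group $\Aff(K)$ of continuous affine functions is a metrically complete dimension group with state space $K$. Every metrisable $K$ is the trace simplex of a $\mathrm C^*$-algebra \cite{Bla}, and the simplex of pseudo-rank functions of a regular ring \cite{GooCh}.

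\begin{theorem}\label{t:C}
There is a Choquet simplex of weight $\aleph_2$ that is affinely homeomorphic neither to the set of invariant states of a group action on a $\mathrm C^*$-algebra, nor to the set of pseudo-rank functions of a regular ring. In particular, it is neither a trace simplex nor the simplex of invariant measures of a group action on a compact Hausdorff space.
\end{theorem}

Several ideas in the proofs are borrowed. The use of Kuratowski's free sets in realisation problems is due to Wehrung \cite{Weh98,Weh13}. The proof of Theorem \ref{t:C} is an approximate form of his argument, combined with the classical example of pairwise consistent marginals that have no joint distribution \cite{Vor}. The sign rule is that of graded determinant lines \cite{Del}. Producing regular rings by inverting full matrices goes back to Cohn and Schofield \cite{Cohn,Sch}. Some cases remain open: we do not know whether $\aleph_4$ can be lowered to $\aleph_2$, whether characteristic $2$ is a true exception, or whether every \emph{metrically complete} $\ell$-group is the $K_0$ of an AF algebra.

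The paper is organised as follows. Section \ref{s:rank} reduces the computation of $K_0$ to properties of a rank function. Section \ref{s:generic} establishes these properties for generic matrices, and Section \ref{s:regular} deduces Theorem \ref{t:A}. The proof of Theorem \ref{t:B} occupies Sections \ref{s:det}--\ref{s:sign}; the standard facts on determinants that it uses are verified in Appendix \ref{s:app}. Section \ref{s:simplex} proves Theorem \ref{t:C}.

\section{Rank functions with values in a lattice-group}\label{s:rank}

\begin{definition}
Let $G\in\Gr$. A \emph{$G$-rank} on a ring $R$ assigns an element $\rk a\in G^+$ to each rectangular matrix $a$ over $R$, so that
\[
\rk 0=0,\qquad \rk 1=1,\qquad \rk(ab)\le\rk a\wedge\rk b,\qquad \rk(a\oplus b)=\rk a+\rk b .
\]
It is \emph{faithful} if $\rk a=0$ implies $a=0$. It is \emph{full} if every $g$ with $0\le g\le1$ is the rank of an idempotent of $R$. It is \emph{generic} if for all $n$ and $a,b\in M_n(R)$ there is $y\in M_n(R)$ with $\rk(ayb)=\rk a\wedge\rk b$.
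\end{definition}

\begin{remark}\label{r:rank}
The axioms give $\rk(a+b)\le\rk a+\rk b$. Hence the rank of a matrix is at most the sum of the ranks of its entries. Equivalent idempotents have equal ranks, and ranks add on orthogonal idempotents. If the rank is full, every $g$ with $0\le g\le n$ is the rank of a diagonal idempotent of $M_n(R)$, because $g=\sum_{j=0}^{n-1}((g-j)\vee0)\wedge1$.
\end{remark}

Write $V(R)$ for the monoid of equivalence classes of idempotent matrices over $R$.

\begin{lemma}\label{l:V}
Let $R$ be a regular ring with a faithful and full $G$-rank.
\begin{enumerate}
\item If $e,f\in M_n(R)$ are idempotents and $a\in fM_n(R)e$, there are equivalent idempotents $e'\le e$ and $f'\le f$ of rank $\rk a$.
\item If the rank is generic, idempotents of equal rank are equivalent.
\item If idempotents of equal rank are equivalent, then $R$ is unit-regular and $\rk$ induces an isomorphism $K_0(R)\cong G$.
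\end{enumerate}
\end{lemma}

\begin{proof}
(1) Choose $b_0$ with $ab_0a=a$, and put $b=eb_0ab_0f$. Then $aba=a$ and $bab=b$. Take $e'=ba$ and $f'=ab$.

(2) If $\rk e=\rk f$, apply (1) to an element $a=fye$ of that rank. Then $e-e'$ and $f-f'$ have rank $0$, so they vanish.

(3) By Remark \ref{r:rank}, $\rk\colon V(R)\to G^+$ is an isomorphism of monoids. A regular ring with cancellative $V(R)$ is unit-regular \cite[Theorem 4.5]{GooVN}.
\end{proof}

\section{Generic matrices}\label{s:generic}

An algebra over an extension of $k$ is a $k$-algebra, so we may assume that $k$ is infinite. Let $D$ be the free skew field over $k$ on variables $\xi_{m,a,b}$, where $m,a,b\ge1$. We use two of its properties.
\begin{itemize}
\item[F1.] Every $k$-algebra homomorphism from $k\langle\xi\rangle$ to a division algebra extends to a local subring of $D$, with kernel the maximal ideal of that subring. This is the universal property of $D$ \cite{Cohn}.
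\item[F2.] Let $\Lambda=\Lambda_0+\sum_\nu\Lambda_\nu\xi_\nu$ with coefficients in $M_d(k)$. Let $\mathcal L$ be the span of all the coefficients, including $\Lambda_0$. Then the rank of $\Lambda$ over $D$ is the minimum of $d-\dim U+\dim\mathcal LU$ over the subspaces $U\subseteq k^d$ \cite[Theorem 1]{FR}.
\end{itemize}

Fix a set $I$. Let $\Omega_I$ be the set of pairs $(q,z)$, where $q\ge1$ and $z\in[0,1]^I$ has all its coordinates in $\frac1q\Z$. Such points $z$ are dense, so we may identify $f\in\nabla_I$ with the function $(q,z)\mapsto f(z)$. Put
\[
\Pi_I=\prod_{(q,z)\in\Omega_I}M_q(D).
\]
For a matrix $a$ over $\Pi_I$, let $\rk a$ be the function $(q,z)\mapsto\frac1q\operatorname{rank}_Da(q,z)$.

\begin{definition}
For $f\in\nabla_I$ with $0\le f\le1$, let $E_f(q,z)$ be the diagonal matrix whose first $qf(z)$ diagonal entries are $1$ and whose other entries are $0$. For $m\ge1$, let $\Xi_m(q,z)=(\xi_{m,a,b})_{a,b\le q}$. Let $S_I$ be the $k$-subalgebra of $\Pi_I$ generated by all $E_f$ and $\Xi_m$.

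Let $R_I$ be the \emph{rational closure} of $S_I$. It consists of the elements $b\Lambda^{-1}c$, where $b$ is a row over $S_I$, $c$ is a column over $S_I$, and $\Lambda$ is a square matrix over $S_I$ that is invertible over $\Pi_I$.
\end{definition}

As usual, block matrices show that $R_I$ is a subalgebra of $\Pi_I$, and that every matrix over $R_I$ has the form $b\Lambda^{-1}c$ with rectangular $b$ and $c$.

\begin{lemma}\label{l:PL}
If $a$ is a matrix over $S_I$, then $\rk a\in\nabla_I$.
\end{lemma}

\begin{proof}
We may assume that $a$ is square. Elementary operations turn
\[
\begin{pmatrix}u+vw&0\\0&1\end{pmatrix}\quad\text{into}\quad\begin{pmatrix}u&v\\-w&1\end{pmatrix}.
\]
Repeated use of this adds an integer constant to the rank and makes each entry a linear combination of $1,E_{f_1},\dots,E_{f_r},\Xi_1,\dots,\Xi_r$. For $j\subseteq\{1,\dots,r\}$ put
\[
P_j=\prod_{i\in j}E_{f_i}\prod_{i\notin j}(1-E_{f_i}),\qquad
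h_j=\rk P_j=\Bigl(\bigwedge_{i\in j}f_i-\bigvee_{i\notin j}f_i\Bigr)\vee0,
\]
where an empty meet is $1$ and an empty join is $0$. The $P_j$ are orthogonal idempotents with sum $1$. So
\[
a=\sum_jA_j\otimes P_j+\sum_mB_m\otimes\Xi_m
\]
for some $N$ and some $A_j,B_m\in M_N(k)$. We claim that
\begin{equation}\label{e:rank}
\rk a=\bigwedge_{(U_j)}\ \sum_j\Bigl(N-\dim U_j+\dim\bigl(A_jU_j+\textstyle\sum_{m,l}B_mU_l\bigr)\Bigr)h_j,
\end{equation}
where $(U_j)$ ranges over all families of subspaces of $k^N$. Only finitely many integer combinations of the $h_j$ occur on the right, so the claim proves the lemma.

Fix $(q,z)$ and put $V_j=P_j(q,z)k^q$, a space of dimension $qh_j(z)$. The coefficients of the linear matrix $a(q,z)$ span
\[
\mathcal L=k\cdot\sum_jA_j\otimes P_j(q,z)+\sum_mB_m\otimes M_q(k).
\]
The function $U\mapsto\dim\mathcal LU-\dim U$ is submodular. So the sum of two subspaces at which it is minimal is another such subspace, and there is a largest one, say $U$.

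The group $H=\prod_j\mathrm{GL}(V_j)$ acts on the second tensor factor and normalises $\mathcal L$. Hence it preserves $U$. As $k$ is infinite, $H$ spans $\prod_j\operatorname{End}(V_j)$. Therefore $U=\bigoplus_jU_j\otimes V_j$, where we take $U_j=0$ if $V_j=0$. For every subspace of this form,
\[
\mathcal LU=\bigoplus_j\Bigl(A_jU_j+\sum_{m,l}B_mU_l\Bigr)\otimes V_j .
\]
By F2, equation \eqref{e:rank} holds at $(q,z)$ if we restrict to families with $U_j=0$ whenever $V_j=0$. This restriction does not affect the minimum, since replacing such a $U_j$ by $0$ cannot increase the sum at $(q,z)$.
\end{proof}

\begin{lemma}\label{l:generic}
The function $\rk$ is a faithful, full and generic $\nabla_I$-rank on $R_I$. A square matrix over $R_I$ that is invertible over $\Pi_I$ is invertible over $R_I$.
\end{lemma}

\begin{proof}
For $a=b\Lambda^{-1}c$, consider the matrix $a'=\left(\begin{smallmatrix}\Lambda&c\\b&0\end{smallmatrix}\right)$ over $S_I$. Then $\rk a=\rk a'-\rk\Lambda$, which lies in $\nabla_I$ by Lemma \ref{l:PL}. If $a$ is invertible over $\Pi_I$, then so is $a'$, and $-a^{-1}$ is a corner of its inverse. The rank axioms and faithfulness hold pointwise. The idempotents $E_f$ give fullness.

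Let $a,b\in M_n(R_I)$. There is $r$ such that all their values have entries in the subfield $D_0$ generated over $k$ by the $\xi_{m,\cdot,\cdot}$ with $m\le r$. Let $y$ be an $n\times n$ matrix whose entries are distinct $\Xi_m$ with $m>r$.

Evaluate at a point $(q,z)$, so that the entries of $y$ become distinct variables. Let $\rho$ be the smaller of the ranks of $a$ and $b$ over $D$. Choose a matrix $y_0$ over $D_0$ such that $ay_0b$ has rank $\rho$. Apply F1 to a homomorphism $k\langle\xi\rangle\to D_0$ that sends $y$ to $y_0$ and fixes the variables with $m\le r$. This gives $\varphi\colon O\to D_0$ with $O$ local.

The elements of $O\cap D_0$ fixed by $\varphi$ form a subfield containing the generators of $D_0$. So $D_0\subseteq O$, and $\varphi(ayb)=ay_0b$. A square matrix over $O$ with invertible image under $\varphi$ is invertible. Hence $ayb$ has an invertible $\rho\times\rho$ submatrix, and its rank is $\rho$.
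\end{proof}

\begin{proposition}\label{p:regular}
The ring $R_I$ is regular.
\end{proposition}

\begin{proof}
Let $a\in R_I$ and $e=E_{\rk a}$. Using genericity twice, choose $y,y'$ with $\rk(eyay'e)=\rk a=\rk e$. Then $c=eyay'e+1-e$ is invertible at each point, hence in $R_I$. Put $b=y'ec^{-1}ey$. Then $ab(ay'e)=ay'e$. At each point $ay'e$ has the same rank as $a$, and therefore the same image. So $aba=a$.
\end{proof}

\section{The lattice-groups realised by regular rings}\label{s:regular}

\begin{proof}[Proof of Theorem \ref{t:A}]
Given $G\in\Gr$, let $I$ be its unit interval and let $\pi\colon\nabla_I\to G$ be the canonical surjection. By Remark \ref{r:rank}, the elements $a\in R_I$ with $\pi(\rk a)=0$ form an ideal. Let $R(G)$ be the quotient by this ideal. It is regular, and $\pi\circ\rk$ descends to a faithful, full and generic $G$-rank on it. By Lemma \ref{l:V}, $R(G)$ is unit-regular and $K_0(R(G))\cong G$.

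A morphism $G\to G'$ restricts to a map $\psi\colon I\to I'$ of unit intervals. Precomposition with $(q,z)\mapsto(q,z\circ\psi)$ is a homomorphism $\Pi_I\to\Pi_{I'}$. It sends $\Xi_m$ to $\Xi_m$ and $E_f$ to $E_{\psi_*f}$, where $\psi_*\colon\nabla_I\to\nabla_{I'}$ is induced by $\psi$. So it maps $R_I$ into $R_{I'}$. It transforms ranks by $\psi_*$, and therefore descends to a homomorphism $R(G)\to R(G')$. This assignment is functorial, and it makes the isomorphism $K_0(R(G))\cong G$ natural.

Now let $G$ be metrically complete. Let $\overline R(G)$ be the completion of $R(G)$ in the metric $\|\rk(a-b)\|$. The ring operations and the rank are uniformly continuous. So $\overline R(G)$ is a $k$-algebra with a faithful and full $G$-rank. It is functorial in $G$, since morphisms of $\Gr$ do not increase norms.

We check regularity. Suppose that $aba=a$ in $R(G)$, and let $a'=a+d$. Then
\[
c=a'-a'ba'=d-abd-dba'
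\]
has rank at most $3\rk d$. Choose $c'$ with $cc'c=c$ and $c'cc'=c'$. The element $b'=b+(1-ba')c'(1-a'b)$ satisfies $a'b'a'=a'$ and $\rk(b'-b)\le3\rk d$. So for any sequence $(a_j)$ in $R(G)$ whose consecutive distances are summable, there is a Cauchy sequence $(b_j)$ with $a_jb_ja_j=a_j$. Hence $\overline R(G)$ is regular.

Let $e,f$ be idempotent matrices of equal rank over $\overline R(G)$. Approximate them by matrices over $R(G)$ and use genericity there. This gives $y$ with $\|\rk e-\rk(fye)\|$ as small as we please. By Lemma \ref{l:V}(1) there are equivalent $e_1\le e$ and $f_1\le f$ with $\|\rk(e-e_1)\|\le\frac12$. Repeat this with $e-e_1$ and $f-f_1$, and so on, with error $2^{-j}$ at step $j$. The elements implementing the equivalences $e_j\sim f_j$ form convergent series, and their sums implement $e\sim f$. Thus Lemma \ref{l:V}(3) applies.

Finally, the pseudo-rank functions of a regular ring correspond to the states of its $K_0$ \cite[Proposition 17.12]{GooVN}. So $\|\rk a\|$ is the supremum of all pseudo-ranks of $a$, which is the norm used in \cite{GooMC}.
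\end{proof}

This gives a ring-theoretic meaning to the denominators of \cite{AMS}.

\begin{corollary}
The assignment $X\mapsto\overline R(\mathrm C_a(X))$ is a faithful contravariant functor from normal a-spaces to metrically complete regular $k$-algebras. The maximal ideals of this ring correspond to the points of $X$. The quotient at $x$ is a ring of $\zeta(x)\times\zeta(x)$ matrices over a division ring if $\zeta(x)>0$, and it has no minimal right ideals if $\zeta(x)=0$.
\end{corollary}

\begin{proof}
The composite with $K_0$ is the duality of \cite{AMS}, so the functor is faithful. The ideals and quotients of a unit-regular ring correspond to those of its $K_0$ \cite[Chapter 15]{GooVN}. By \cite{AMS}, the simple quotients of $\mathrm C_a(X)$ are given by evaluation at points. The quotient at $x$ is $\frac1{\zeta(x)}\Z$ if $\zeta(x)>0$, and is dense in $\R$ otherwise.
\end{proof}

\section{Determinants of loops}\label{s:det}

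In this section and the next two, $|I|\ge\aleph_4$, and $A$ is an algebra of one of the two kinds in Theorem \ref{t:B} with $K_0(A)=\nabla_I$. We shall reach a contradiction. Both kinds have cancellation, so $V(A)=\nabla_I^+$. In the $\mathrm C^*$-case, ``idempotent'' means projection, and isomorphisms between idempotents are partial isometries.

For a closed set $Z\subseteq[0,1]^I$, let $A_Z$ be the quotient of $A$ by the (closed) ideal generated by the idempotents whose class vanishes on $Z$. Put
\[
\D(Z)=\mathrm C(Z,\R)\big/\{g|_Z\mid g\in\nabla_I\}.
\]
We do not take the closure of the subgroup. The following is proved in Appendix \ref{s:app}.

\begin{proposition}\label{p:det}
Each automorphism $u$ of an idempotent matrix over $A_Z$ has a determinant $\Delta_Z(u)\in\D(Z)$, with the following properties.
\begin{enumerate}
\item $\Delta_Z$ is additive on composites and on direct sums, and is invariant under conjugation by isomorphisms.
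\item $\Delta_Z$ commutes with restriction to closed subsets of $Z$.
\item The exchange of the two summands of $p\oplus p$ has determinant $[p]/2$.
\end{enumerate}
\end{proposition}

For each $g\in\nabla_I^+$ choose an idempotent matrix $p_g$ of class $g$. A \emph{word} is a finite sequence $\bg=(g_1,\dots,g_r)$ of elements of $\nabla_I^+$, called its \emph{letters}. Put $p_\bg=\bigoplus_l p_{g_l}$ and $|\bg|=\sum_l g_l$. For each pair of words choose an isomorphism $v(\bg,\bh)$ from a subidempotent of $p_\bg$ to a subidempotent of $p_\bh$, both of class $|\bg|\wedge|\bh|$. If $|\bg|=|\bh|$ on $Z$, it becomes an isomorphism $p_\bg\to p_\bh$ over $A_Z$.

\begin{definition}
A \emph{path} from one word to another is a finite sequence of moves. Each move either permutes the letters, or replaces a subword $\bg$ by $\bh$ through $v(\bg,\bh)$, or is the reverse of such a replacement. The path is \emph{valid on $Z$} if $|\bg|=|\bh|$ on $Z$ for all its replacements. It then defines an isomorphism over $A_Z$.

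Each path also carries a \emph{weight}, a continuous real function, which is $0$ unless otherwise specified. Weights add under composition and direct sum, and change sign under reversal. A \emph{loop} is a path from a word to itself. If a loop $\lambda$ is valid on $Z$, we define $\Delta_Z(\lambda)$ to be the determinant of its automorphism plus its weight. Two paths $\pi,\pi'$ with the same ends, both valid on $Z$, \emph{agree on $Z$} if $\Delta_Z(\pi^{-1}\pi')=0$.
\end{definition}

By Proposition \ref{p:det}, agreement is an equivalence relation. It is compatible with composition, direct sum, reversal and restriction.

We now use the size of $I$ through the following theorem.

\begin{theorem}[Kuratowski \cite{Kur}]\label{t:Kur}
Let $|B|\ge\aleph_{m+n}$, and let $\Phi$ assign to each $n$-element subset of $B$ a subset of $B$ of cardinality less than $\aleph_m$. Then some $(n+1)$-element set $F\subseteq B$ satisfies $i\notin\Phi(F\setminus\{i\})$ for all $i\in F$.
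\end{theorem}

Partition $I$ into \emph{blocks} of four coordinates each. For a set $S$ of blocks, let $\nabla(S)$ consist of the elements of $\nabla_I$ that depend only on the blocks in $S$.

For each loop $\lambda$ of weight $0$, consider its determinant on the largest set on which it is valid. By Tietze's Theorem we may represent it by a continuous function $f_\lambda$ on $[0,1]^I$. This function depends on countably many blocks. For a set $S$ of three blocks, only countably many such loops have all their letters in $\nabla(S)$. So the corresponding $f_\lambda$ all depend on one countable set $\Phi(S)$ of blocks.

Theorem \ref{t:Kur}, with $m=1$ and $n=3$, gives four blocks, which we name $1,2,3,4$. Let $Q$ be the face of $[0,1]^I$ on which all other blocks vanish. From now on $Z$ is a closed subset of $Q$, and weights are functions on $Q$. A path is \emph{supported in} $S\subseteq\{1,2,3,4\}$ if all its letters lie in $\nabla(S)$ and its weight depends only on $S$.

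\begin{lemma}\label{l:free}
If a loop is supported in $S$ and valid on $Z$, its determinant is represented by a continuous function on $Q$ that depends only on $S$.
\end{lemma}

\begin{proof}
We may assume that the loop $\lambda$ has weight $0$. If $i\in\{1,2,3,4\}\setminus S$, its letters lie in $\nabla(\{1,2,3,4\}\setminus\{i\})$. So $f_\lambda$ does not depend on block $i$.
\end{proof}

The next lemma lets us use a spare block and then eliminate it. Let $i\notin S$, and let $\varphi$ be a tuple of at most four elements of $\nabla(S)^+$. Let $\hat\varphi\colon Q\to Q$ replace block $i$ by the values of $\varphi$, truncated at $1$ and padded with zeros. We call $\hat\varphi(Z)$ the set obtained from $Z$ by \emph{substituting $\varphi$ in block $i$}.

\begin{lemma}\label{l:subst}
Suppose that membership of $Z$ depends only on $S$, so that $\hat\varphi(Z)\subseteq Z$.
\begin{enumerate}
\item If $f\in\mathrm C(Q,\R)$ depends only on $S$ and is zero in $\D(\hat\varphi(Z))$, then it is zero in $\D(Z)$. Hence two paths supported in $S$ that agree on $\hat\varphi(Z)$ agree on $Z$.
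\item Let $\rho$ be a path supported in $S\cup\{i\}$ and valid on $\hat\varphi(Z)$, whose ends have their letters in $\nabla(S)$. Then some path supported in $S$ and valid on $Z$ agrees with $\rho$ on $\hat\varphi(Z)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Note first that a path supported in $S$ and valid on $\hat\varphi(Z)$ is valid on $Z$.

(1) If $f=g$ on $\hat\varphi(Z)$ with $g\in\nabla_I$, then $f=f\circ\hat\varphi=g\circ\hat\varphi$ on $Z$. The function $g\circ\hat\varphi$ is again the restriction of an element of $\nabla_I$. The second assertion follows from Lemma \ref{l:free}.

(2) Let $\rho$ go from $\bg$ to $\bh$. By Lemma \ref{l:free}, the determinant of $v(\bg,\bh)^{-1}\rho$ on $\hat\varphi(Z)$ is represented by a function $f$ that depends only on $S\cup\{i\}$. Take the move $v(\bg,\bh)$ with weight $f\circ\hat\varphi$.
\end{proof}

\section{Making addition natural}\label{s:natural}

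We use the first three blocks in turn. Block $1$ gives coherent identifications between equal dimensions. Block $2$ gives addition paths that respect these identifications. Block $3$ gives universal formulas for the failure of addition to be associative and commutative. We write $\nabla(i)$ for $\nabla(\{i\})$.

Let $t$ be the first coordinate of block $1$. Let $2\le i<j\le4$, $g\in\nabla(i)^+$ and $h\in\nabla(j)^+$. Lemma \ref{l:subst}(2) gives a path
\[
\iota(g,h)\colon(g)\to(h),
\]
supported in $\{i,j\}$ and valid on $\{g=h\le1\}$, that agrees with $v(t,h)\,v(t,g)^{-1}$ after substituting $g$ in block $1$.

\begin{lemma}\label{l:iota}
For $f\in\nabla(2)^+$, $g\in\nabla(3)^+$ and $h\in\nabla(4)^+$, the paths $\iota(g,h)\,\iota(f,g)$ and $\iota(f,h)$ agree on $\{f=g=h\le1\}$.
\end{lemma}

\begin{proof}
After substituting $f$ in block $1$, both agree with $v(t,h)\,v(t,f)^{-1}$. Apply Lemma \ref{l:subst}(1).
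\end{proof}

Let $a,b$ be the first two coordinates of block $2$, and put $w=v((a,b),(a+b))$. Let $j\in\{3,4\}$ and $g,h\in\nabla(j)^+$. Lemma \ref{l:subst}(2) gives a path
\[
\omega(g,h)\colon(g,h)\to(g+h),
\]
supported in $\{j\}$ and valid on $\{g+h\le1\}$, that agrees with
\[
\iota(a+b,g+h)\;w\;\bigl(\iota(a,g)\oplus\iota(b,h)\bigr)^{-1}
\]
after substituting $(g,h)$ in block $2$.

\begin{lemma}\label{l:omega}
For $g,h\in\nabla(3)^+$ and $g',h'\in\nabla(4)^+$, the paths
\[
\omega(g',h')\bigl(\iota(g,g')\oplus\iota(h,h')\bigr)\quad\text{and}\quad\iota(g+h,g'+h')\,\omega(g,h)
\]
agree on $\{g=g',\ h=h',\ g+h\le1\}$.
\end{lemma}

\begin{proof}
Substitute $(g,h)$ in block $2$. By Lemma \ref{l:iota}, both paths then agree with
\[
\iota(a+b,g'+h')\,w\,\bigl(\iota(a,g)\oplus\iota(b,h)\bigr)^{-1}.
\]
Both are supported in $\{3,4\}$, so Lemma \ref{l:subst}(1) applies.
\end{proof}

For $f,g,h\in\nabla(j)^+$ with $j\in\{3,4\}$, define the loops
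\begin{align*}
\mathsf A(f,g,h)&=\omega(f+g,h)\,\bigl(\omega(f,g)\oplus1\bigr)\,\bigl(1\oplus\omega(g,h)\bigr)^{-1}\,\omega(f,g+h)^{-1},\\
\mathsf C(g,h)&=\omega(h,g)\,\chi\,\omega(g,h)^{-1},
\end{align*}
where $\chi$ exchanges the two letters. They are valid on $\{f+g+h\le1\}$ and $\{g+h\le1\}$, respectively.

\begin{proposition}\label{p:universal}
There are continuous functions $\alpha\colon[0,1]^3\to\R$ and $\gamma\colon[0,1]^2\to\R$ such that, for all $f,g,h\in\nabla(4)^+$,
\begin{align*}
\Delta_Z\mathsf A(f,g,h)&=\alpha(f,g,h)&&\text{if }f+g+h\le1\text{ on }Z,\\
\Delta_Z\mathsf C(g,h)&=\gamma(g,h)&&\text{if }g+h\le1\text{ on }Z.
\end{align*}
\end{proposition}

\begin{proof}
Let $c_1,\dots,c_4$ be the coordinates of block $3$. By Lemma \ref{l:free}, the determinant of $\mathsf A(c_1,c_2,c_3)$ on $\{c_1+c_2+c_3\le1\}$ is represented by a continuous function of these coordinates. Let $\alpha$ be its restriction to $c_4=0$.

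It suffices to treat $Z=\{f+g+h\le1\}$. Let $Z'$ be obtained from $Z$ by substituting $(f,g,h)$ in block $3$. By Lemma \ref{l:omega}, the loop $\mathsf A(f,g,h)$ agrees on $Z'$ with the conjugate of $\mathsf A(c_1,c_2,c_3)$ by $\iota(c_1+c_2+c_3,f+g+h)$. So the first formula holds on $Z'$. Both of its sides are represented by functions of block $4$ alone, so it holds on $Z$ by Lemma \ref{l:subst}(1).

The function $\gamma$ is obtained in the same way from $\mathsf C(c_1,c_2)$, by setting $c_3=c_4=0$.
\end{proof}

\section{The sign rule, and a lattice-group realised by no AF algebra}\label{s:sign}

Let $s,x,y,\eps$ be the coordinates of block $4$, and let
\[
Z=\{2s+x+y+2\eps\le1\}.
\]
For a family $u_{ij}$ indexed by $i,j\in\{0,1\}$, put $\square u_{ij}=u_{00}-u_{10}-u_{01}+u_{11}$. Define a continuous function on $Z$ by
\begin{multline}\label{e:Theta}
\Theta=\square\,\alpha(s+i\eps,\,x,\,s+y+j\eps)-\square\,\alpha(s+i\eps,\,y,\,s+x+j\eps)\\
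+\square\,\gamma(s+x+i\eps,\,s+y+j\eps).
\end{multline}

\begin{lemma}\label{l:sign}
$\Theta=\eps/2$ in $\D(Z)$.
\end{lemma}

\begin{proof}
Identify $m\in\N^4$ with $m_1s+m_2x+m_3y+m_4\eps\in\nabla(4)^+$. Let $[m]$ be the word consisting of $m_1$ copies of $s$, then $m_2$ copies of $x$, and so on. Put $\theta_m=v([m],(m))$, a path that is valid everywhere. Let $\sigma_{m,n}\colon[m][n]\to[m+n]$ be the permutation that preserves the order among equal letters. When $m+n\le1$ on $Z$, define
\[
\delta(m,n)=\Delta_Z\bigl(\theta_{m+n}^{-1}\,\omega(m,n)\,(\theta_m\oplus\theta_n)\,\sigma_{m,n}^{-1}\bigr).
\]
Thus, up to conjugation by the $\theta$'s, the path $\omega(m,n)$ is $\sigma_{m,n}$ followed by a loop of determinant $\delta(m,n)$.

By Proposition \ref{p:det}(1), inserting one loop into another adds their determinants. The permutations $\sigma$ satisfy the associative law. The permutation $\sigma_{n,m}\,\chi\,\sigma_{m,n}^{-1}$, where $\chi$ now exchanges the subwords $[m]$ and $[n]$, acts on the copies of the $l$-th letter with sign $(-1)^{m_ln_l}$. So Propositions \ref{p:det}(3) and \ref{p:universal} give the following identities in $\D(Z)$, whenever the arguments have sum at most $1$ on $Z$:
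\begin{align*}
\alpha(m,n,r)&=\delta(m+n,r)+\delta(m,n)-\delta(n,r)-\delta(m,n+r),\\
\gamma(m,n)&=\delta(n,m)-\delta(m,n)+\tfrac12(m_1n_1s+m_2n_2x+m_3n_3y+m_4n_4\eps).
\end{align*}
Put
\begin{align*}
d_1&=\square\,\delta(s+x+i\eps,\ s+y+j\eps),\\
d_2&=\square\,\delta(s+y+i\eps,\ s+x+j\eps),\\
d_3&=\square\,\delta(s+i\eps,\ s+x+y+j\eps).
\end{align*}
The operator $\square$ kills terms that depend on only one of $i$ and $j$, and it is symmetric in $i$ and $j$. So the three $\square$-expressions in \eqref{e:Theta} equal $d_1-d_3$, $d_2-d_3$ and $d_2-d_1+\frac12\square(s+ij\eps)$, respectively. Hence $\Theta=\eps/2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:B}]
Set blocks $1,2,3$ equal to zero. By Lemma \ref{l:sign}, there is $L\in\nabla(4)$ such that $\Theta=\eps/2+L$ on $Z$ as real functions. Since $L$ is piecewise affine, there are an open ball $U\subseteq\R^3$ and $\eps_0>0$ such that $U\times[0,\eps_0]\subseteq Z$ and $L$ is affine with integer coefficients on this set. Now $\Theta$ vanishes when $\eps=0$. Therefore $L=n\eps$ there for some $n\in\Z$, and
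\[
\Theta(s,x,y,\eps)=\bigl(n+\tfrac12\bigr)\eps\qquad\text{on }U\times[0,\eps_0].
\]

On the other hand, write $u=(s,x,y)$. Each of the three expressions in \eqref{e:Theta} has the form $\square\,F(u+i\eps e+j\eps e')$, with $F$ continuous and $e,e'\in\R^3$ fixed:
\[
\begin{array}{lll}
F(u)=\alpha(s,x,s+y),& e=(1,0,-1),& e'=(0,0,1);\\
F(u)=\alpha(s,y,s+x),& e=(1,-1,0),& e'=(0,1,0);\\
F(u)=\gamma(s+x,s+y),& e=(0,1,0),& e'=(0,0,1).
\end{array}
\]
Let $\psi$ be a smooth function with compact support in $U$ and integral $1$. For small $\eps$,
\[
\int\psi(u)\;\square F(u+i\eps e+j\eps e')\,du=\int F(u)\;\square\psi(u-i\eps e-j\eps e')\,du=O(\eps^2).
\]
Thus $(n+\frac12)\eps=O(\eps^2)$ as $\eps\to0$. This is impossible, since $n$ is an integer.
\end{proof}

The theorem has a consequence that concerns only countable groups.

\begin{corollary}
There is no functor $\mathcal A$ from the countable objects of $\Gr$ to AF $\mathrm C^*$-algebras and unital $*$-homomorphisms with a natural isomorphism $K_0(\mathcal A(G))\cong G$.
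\end{corollary}

\begin{proof}
Let $|I|=\aleph_4$. The inductive limit of the algebras $\mathcal A(\nabla_J)$, over the finite sets $J\subseteq I$, would be an AF algebra with $K_0=\nabla_I$.
\end{proof}

\begin{remark}
Piecewise linearity was used only in the last step, to control $L$. That step fails for the metric completion $\mathrm C_a([0,1]^I)$ of $\nabla_I$, and so our argument says nothing about AF realisations of metrically complete groups.
\end{remark}

\section{Completeness without the lattice order}\label{s:simplex}

We construct the simplex of Theorem \ref{t:C}. For finite $S\subseteq\omega_2$ we define, by induction on $|S|$, a finite-dimensional simplex $K_S$, compatible affine maps $K_S\to K_T$ for $T\subseteq S$, and a map $\sigma_S\colon\{0,1\}^S\to K_S$ that commutes with restriction.

Let $K_\emptyset$ be a point. Let $K_{\{i\}}=[0,1]$, with $\sigma_{\{i\}}$ the inclusion. For $|S|\ge2$, the limit $M_S=\varprojlim_{T\subsetneq S}K_T$ is a polytope, and it receives a map from $\{0,1\}^S$. Let $K_S$ be the simplex whose vertex set is the disjoint union of $\{0,1\}^S$ and the vertex set of $M_S$. It has an evident affine surjection onto $M_S$, and $\sigma_S$ is the inclusion.

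Put $K=\varprojlim K_S$. It is the state space of the dimension group $\varinjlim\Aff(K_S)$, and hence a Choquet simplex \cite[Theorem 10.17]{GooPO}. It has weight $\aleph_2$, and the functions that factor through some $K_S$ are dense in $\Aff(K)$. Let $f_i\colon K\to K_{\{i\}}=[0,1]$ be the projections, and let $\sigma\colon\{0,1\}^{\omega_2}\to K$ be the limit of the $\sigma_S$.

Each map $K_S\to M_S$ is onto. So, by induction on $|S|$, any compatible family of points $x_T\in K_T$, indexed by a downward closed family of finite sets, extends to a point of $K$.

\begin{lemma}\label{l:triangle}
Let $B\subseteq\omega_2$ have cardinality $\aleph_2$, and let $\eta>0$. For each two-element set $\{i,j\}\subseteq B$, let $q_{ij}\in\Aff(K)$ satisfy $q_{ij}(x)\le\eta$ whenever $\{f_i(x),f_j(x)\}=\{0,1\}$. Then there are distinct $i,j,l\in B$ and a point of $K$ at which $q_{ij}$, $q_{il}$ and $q_{jl}$ are all at most $3\eta$.
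\end{lemma}

\begin{proof}
Choose a finite set $S_{ij}\supseteq\{i,j\}$ such that $q_{ij}$ is within $\eta$ of a function that factors through $K_{S_{ij}}$. By Theorem \ref{t:Kur} there are distinct $i,j,l\in B$ with $l\notin S_{ij}$, $j\notin S_{il}$ and $i\notin S_{jl}$.

Let $1_i$ be the indicator function of $\{i\}$. Put $x_{ij}=\frac12(\sigma(1_i)+\sigma(1_j))$, and define $x_{il}$ and $x_{jl}$ likewise. Then $q_{ij}(x_{ij})\le\eta$. The points $x_{ij}$ and $x_{il}$ have the same image in $K_{S_{ij}\cap S_{il}}$, namely that of $\frac12(\sigma(1_i)+\sigma(0))$. The same holds for the other two intersections. So some $x\in K$ has the same image as $x_{ij}$ in $K_{S_{ij}}$, and similarly for the other two pairs. Then $q_{ij}(x)\le q_{ij}(x_{ij})+2\eta\le3\eta$, and likewise for $q_{il}$ and $q_{jl}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:C}]
Suppose that $K$ is the set of invariant states of a group action on a $\mathrm C^*$-algebra $A$. The Jordan decomposition of a self-adjoint functional is unique, so both parts of an invariant functional are invariant. Hence the adjoint of the evaluation map $A_{\mathrm{sa}}\to\Aff(K)$ is isometric, and the evaluation map is a quotient map of Banach spaces.

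Let $\eta=\frac18$. Choose self-adjoint $a_i$ with $\|a_i\|^2\le1+\eta$ and $\varphi(a_i)=2f_i(\varphi)-1$ for all $\varphi\in K$. Put
\[
q_{ij}(\varphi)=1+\tfrac12\varphi(a_ia_j+a_ja_i)=1+\tfrac12\varphi\bigl(a_i^2+a_j^2-(a_i-a_j)^2\bigr).
\]
If $\{f_i(\varphi),f_j(\varphi)\}=\{0,1\}$, then $\varphi((a_i-a_j)^2)\ge4$, so $q_{ij}(\varphi)\le\eta$. Lemma \ref{l:triangle} gives $i,j,l$ and $\varphi$ with
\[
0\le\varphi\bigl((a_i+a_j+a_l)^2\bigr)\le3(1+\eta)+6(3\eta-1)<0,
\]
a contradiction. Tracial states are the invariant states for the inner automorphisms, and invariant measures are the commutative case.

Now suppose that $K$ is the set of pseudo-rank functions of a regular ring $R$, that is, the state space of $K_0(R)$. Let $\eta=\frac1{10}$. The rational span of the image of $K_0(R)$ is dense in $\Aff(K)$. So for each $i$ there are $g\in K_0(R)$ and $n\ge1$ such that $0<g<n$ and $|g/n-f_i|<\eta/2$ on $K$. After multiplying $g$ and $n$ by a positive integer, we have $0\le g\le n[R]$ in $K_0(R)$ \cite[Theorem 4.12]{GooPO}.

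Thus $g=[P]$, where $P\oplus P'\oplus R^r\cong R^{n+r}$ for some $P'$ and $r$. By iteration, $P^t$ is a summand of $R^{tn+r}$ for every $t$. Taking $t$ large and $m=tn+r$, we obtain an idempotent $e_i\in M_m(R)$ with
\[
|\rho(e_i)/m-f_i(\rho)|<\eta/2\qquad\text{for all }\rho\in K,
\]
where $\rho$ is extended to matrices in the usual way.

The integer $m$ is the same for all $i$ in some set $B$ of cardinality $\aleph_2$. The functions $q_{ij}(\rho)=\rho(e_i+e_j-1)/m$ satisfy the hypothesis of Lemma \ref{l:triangle}. For the resulting $i,j,l$ and $\rho$, the matrix
\[
2e_i-1=(e_i+e_j-1)+(e_i+e_l-1)-(e_j+e_l-1)
\]
has rank at most $9\eta m<m$. But its square is $1$, a contradiction.
\end{proof}

\begin{remark}
The weight $\aleph_2$ is optimal. If a Choquet simplex $K$ has weight at most $\aleph_1$, then $\Aff(K)$ has a dense unital subgroup of cardinality at most $\aleph_1$ that is closed under interpolation. By Theorem \ref{t:known}, $K$ is then the trace simplex of an AF algebra.
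\end{remark}

\appendix
\section{Construction of the determinants}\label{s:app}

We prove Proposition \ref{p:det}. For both kinds of algebra, (closed) ideals correspond to ideals of $K_0$, and $K_0(A_Z)=\{g|_Z\mid g\in\nabla_I\}$. It suffices to construct homomorphisms $\Delta_Z\colon\mathrm{GL}_\infty(A_Z)\to\D(Z)$, or $\mathrm U_\infty(A_Z)\to\D(Z)$ in the $\mathrm C^*$-case, that satisfy (2) and (3). Indeed, an automorphism $u$ of $p$ extends to the invertible matrix $u+1-p$. Property (1) then follows because $\D(Z)$ is Abelian, and because an isomorphism of idempotents is implemented by an invertible (or unitary) matrix of larger size.

Suppose first that $A$ is locally matricial over $k$. Then so is $A_Z$. In a product of matrix algebras with minimal idempotents $e_j$, one for each factor, send an invertible matrix $u=(u_j)$ to $\sum_j[e_j]\otimes\det u_j$. This assignment commutes with algebra homomorphisms. It therefore gives a natural homomorphism $\mathrm{GL}_\infty(A_Z)\to K_0(A_Z)\otimes k^\times$.

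Since $-1\ne1$ in $k$ and $\R/\Z$ is divisible, there is a homomorphism $k^\times\to\R/\Z$ sending $-1$ to $\frac12$. Compose with it, and then with the multiplication map $K_0(A_Z)\otimes\R/\Z\to\D(Z)$. The exchange on $p\oplus p$ is sent to $[p]\otimes(-1)$, and then to $[p]/2$.

Suppose next that $A$ is a $\mathrm C^*$-algebra of real rank zero and stable rank one with $K_1(A)=0$. If the coordinates of $z$ have a common denominator, then $K_0(A_{\{z\}})\cong\Z$. Having real rank zero and cancellation, $A_{\{z\}}$ is a matrix algebra. Its trace gives a tracial state of $A$ that induces evaluation at $z$ on $K_0$.

Such points are dense. By weak$^*$ compactness, every $z\in[0,1]^I$ has a tracial state $\tau_z$ with this property. Projections span a dense subspace of $A$. Hence $\tau_z$ is unique, depends continuously on $z$, and factors through $A_Z$ when $z\in Z$.

Stable rank one implies that $K_1(A)\to K_1(A_Z)$ is onto, so $K_1(A_Z)=0$. Each $u\in\mathrm U_\infty(A_Z)$ is therefore the endpoint of a piecewise smooth path $(u_t)$ of unitaries starting at $1$. Let $\Delta_Z(u)$ be the class of the continuous real function
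\[
z\longmapsto\frac1{2\pi\sqrt{-1}}\int_0^1(\tau_z\otimes\mathrm{Tr})(u_t'\,u_t^{-1})\,dt .
\]
This is the de la Harpe--Skandalis determinant. By \cite{HS}, it is well defined modulo the image of $K_0(A_Z)$, and it is a homomorphism. It clearly commutes with restriction. The exchange on $p\oplus p$ equals $\exp(\pi\sqrt{-1}\,e)$ for a projection $e$ equivalent to $p$, so its determinant is $[p]/2$. \qed

\end{document}
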